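\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\G}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\oo}{\mathfrak o}
\newcommand{\Sob}{\mathcal S}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dep}{dep}

\title[Random walks in positive characteristic]{Effective equidistribution of random walks in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

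\begin{document}

\begin{abstract}
We prove effective equidistribution, uniformly in the level, for Zariski dense proximal random walks with dense trace field on adelic quotients over global function fields. The generators need not have algebraic entries. The proof combines property $(\tau)$ with a projection theorem over $\mathbb F_q((t))$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let a locally compact group $G$ act on a homogeneous space $X$ of finite volume. A probability measure $\mu$ on $G$ defines a \emph{random walk} on $X$. If the walk starts with law $\nu$, then its law at time $n$ is $\mu^{*n}*\nu$. The measure $\nu$ is called \emph{stationary} if $\mu*\nu=\nu$.

For real and $p$-adic Lie groups, Benoist and Quint~\cite{BQ1,BQ3} classified the stationary measures of walks with semisimple Zariski closure, and proved equidistribution on average. Their method gives no rate. Rates were obtained on tori by Bourgain, Furman, Lindenstrauss and Mozes~\cite{BFLM}, and on quotients of simple real Lie groups by B\'enard and He~\cite{BH1,BH2}. For a walk started at a point, the latter works assume that the generators have algebraic entries.

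In positive characteristic, Mohammadi and Tamam~\cite{MT} proved property $(\tau)$, along with effective equidistribution of translated diagonals. Their results control a random walk in $L^2$, but give no information on a prescribed starting point. This paper supplies that information. We know of no earlier effective form of the theorems of Benoist and Quint in positive characteristic.

We now describe the setting. Let $F$ be a global function field of characteristic $p$, with ring of adeles $\mathbb A$. Let $\G$ be an absolutely almost simple, simply connected $F$-group of dimension $d$. We assume throughout that its adjoint representation is absolutely irreducible. This means that $p\nmid n+1$ in type $A_n$, that $p\neq2$ in types $B_n,C_n,D_n,E_7,F_4$, and that $p\ne3$ in types $E_6,G_2$.

Fix a place $v$, and let $K=F_v$ have residue field $\mathbb F_q$. Put $G=\G(K)$ and $\g=\mathrm{Lie}(\G)\otimes K$. Fix an $F$-embedding of $\G$ in a special linear group. Write $\|\cdot\|$ for the maximum norm on matrices, and put $G_r=\{g\in G:\|g-1\|\le q^{-r}\}$ for $r\ge1$.

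Let $\mu$ be a probability measure on $G$ with finite support $S$, and let $\Gamma$ be the group generated by $S$. We call $\mu$ \emph{admissible} if
\begin{enumerate}
\item[(A1)] $\Gamma$ is Zariski dense in $\G$;
\item[(A2)] some product of elements of $S$ is proximal on $\g$, that is, it has exactly one eigenvalue of maximal absolute value, counted with multiplicity;
\item[(A3)] the traces $\tr\Ad\gamma$, $\gamma\in\Gamma$, generate a dense subfield of $K$.
\end{enumerate}

Let $X=\G(\mathbb A)/\G(F)$, with invariant probability measure $m_X$. Fix a compact open subgroup $U_0$ of the adelic points of $\G$ away from $v$. By (A2) and strong approximation, $Y:=U_0\backslash X$ equals $G/\Lambda$ for a congruence lattice $\Lambda$. For $y\in Y$ put $\hgt(y)=\min\{\|g\|:y=g\Lambda\}$; we also regard $\hgt$ as a function on $X$. For a measure $\nu$ on $X$ with image $\bar\nu$ in $Y$, put
\[
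c_r(\nu)=\max_{y\in Y}\bar\nu(G_ry).
\]
A \emph{test function} is a bounded function $f$ on $X$ which is invariant under $G_l\times U$, for some $l\ge 1$ and some open subgroup $U\subset U_0$. We let $\Sob(f)$ be the least possible value of $q^{dl/2}[U_0:U]^{1/2}\|f\|_\infty$.

Our main theorem says that non-concentration at one scale, however fine, forces equidistribution with a power saving.

\begin{theorem}\label{thm:main}
Let $\mu$ be admissible. There exist $A,\kappa>0$ with the following property. For every probability measure $\nu$ on $X$, all $r\ge1$ and $n\ge Ar$, and every test function $f$,
\[
\Bigl|\int f\,d(\mu^{*n}*\nu)-\int f\,dm_X\Bigr|\ll\bigl(c_r(\nu)+\nu\{\hgt>q^r\}+q^{-r}\bigr)^\kappa\,\Sob(f).
\]
The constants depend only on $X$, $\mu$ and the choices fixed above.
\end{theorem}

Condition (A3) has no counterpart over $\mathbb R$, and it cannot be dropped. For example, the orbit of $\SL_2(\mathbb F_p((t^{-2})))$ through the base point of $\SL_2(\mathbb F_p((t^{-1})))/\SL_2(\mathbb F_p[t])$ is closed, and it carries an invariant probability measure without atoms.

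Letting $r\to\infty$ gives a quantitative description of stationary measures.

\begin{corollary}\label{cor:stat}
Let $\mu$ be admissible, and let $\nu$ be a stationary probability measure on $X$. Then
\[
\Bigl|\int f\,d\nu-\int f\,dm_X\Bigr|\ll\bigl(\max_y\bar\nu(\{y\})\bigr)^\kappa\,\Sob(f).
\]
In particular, finite $\Gamma$-orbits in $Y$ equidistribute at a rate polynomial in their cardinality.
\end{corollary}

Hecke orbits are finite orbits of the lattice $\Lambda$, and their equidistribution is a form of the equidistribution of diagonals studied in~\cite{MT}. In the corollary, the lattice is replaced by a group which may be thin.

Our second theorem concerns an arbitrary starting point. The \emph{height} of $a\in F$ is $H(a)=\prod_w\max(1,|a|_w)$. The height of an $F$-rational matrix is the largest height of an entry. We use a fixed $F$-basis of $\mathrm{Lie}(\G)$.

\begin{theorem}\label{thm:point}
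Let $\mu$ be admissible. There exist $A,\kappa>0$ with the following property. Let $k\ge1$ and $r\ge Ak$, and let $x\in X$ lie above $g\Lambda$, where $\|g\|\le q^k$. Then at least one of the following holds.
\begin{enumerate}
\item For all $n\ge Ar$ and all test functions $f$,
\[
\Bigl|\int f\,d(\mu^{*n}*\delta_x)-\int f\,dm_X\Bigr|\ll q^{-\kappa k}\Sob(f).
\]
\item There is a product $w$ of at most $k$ elements of $S$ such that, for every $s\in S$, the map $\Ad\bigl((wg)^{-1}s\,wg\bigr)$ is within $q^{-r}$ of an $F$-rational matrix of height at most $q^{Ak}$.
\end{enumerate}
\end{theorem}

Call a scalar or matrix $z$ over $K$ \emph{Diophantine} if, for some $M$, we have $\|z-a\|\gg H(a)^{-M}$ for all $F$-rational $a$. Almost every element of $K$ is Diophantine. By Liouville's inequality, so is every element of $K\setminus F$ which is algebraic over $F$.

\begin{corollary}\label{cor:exp}
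Let $\mu$ be admissible.
\begin{enumerate}
\item Suppose that $\tr\Ad\gamma$ is Diophantine for some $\gamma\in\Gamma$. Then there is $\kappa>0$ such that, for every $x\in X$ and $n\geq 1$,
\[
\Bigl|\int f\,d(\mu^{*n}*\delta_x)-\int f\,dm_X\Bigr|\ll\hgt(x)e^{-\kappa n}\Sob(f).
\]
\item Suppose that $S\subset\G(F)$ and that $\Ad g$ is Diophantine. Then the same bound holds for $x$ above $g\Lambda$, with constants depending on $g$.
\end{enumerate}
\end{corollary}

For instance, let $p$ be odd, $F=\mathbb F_p(t)$, $K=\mathbb F_p((t^{-1}))$ and $z=\sqrt{t^2+1}$. Then part (1) applies to $S=\bigl\{\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right),\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)\bigr\}\subset\SL_2(K)$.

As in~\cite{BFLM,BH1,BH2}, the proof has three phases: we produce positive dimension, raise the dimension, and conclude with a spectral gap. From B\'enard and He we also take the idea of \emph{multislicing}. A distorted ball is cut into layers; a Brascamp--Lieb inequality shows that no layer loses dimension, and a projection theorem shows that one layer gains some.

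Their gain comes from Bourgain's projection theorem~\cite{Bou}. That theorem extends to local fields of characteristic zero~\cite{OR}. Over $K$ it is obstructed by infinitely many closed subfields. We prove a substitute in \S\ref{sec:proj}, starting from the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao~\cite{GGMT}. The other new ingredient is the closing lemma of \S\ref{sec:frame}. It follows two points along the same random word, and this removes the need for algebraic entries.

We do not treat non-proximal walks, or groups whose adjoint representation is reducible.

\section{Notation and preliminaries}

Let $\oo$ be the ring of integers of $K$, let $\varpi$ be a uniformizer, and let $\val$ be the valuation. Logarithms and entropies are taken to base $q$. Let $L$ be the unit ball of $\g$. From now on $\mu$ is admissible. Unless fixed explicitly, the letters $c$ and $C$ denote positive constants which may change from line to line.

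Let $D\ge1$, and let $r$ be large in terms of $D$. Since $\G$ is smooth, the map $g\mapsto\varpi^{-r}(g-1)$ induces an isomorphism
\begin{equation}\label{eq:lin}
G_{r-D}/G_{r+D}\cong\varpi^{-D}L/\varpi^DL.
\end{equation}
If $\|w\|\|w^{-1}\|\le q^D$, then $w^{-1}G_rw$ corresponds to $\Ad(w)^{-1}L$. Since $\Lambda$ is discrete,
\begin{equation}\label{eq:free}
G_r\text{ acts freely on }G_ry\quad\text{if }r\ge C(1+\log\hgt(y)).
\end{equation}
For a measure $\nu$ on $Y$, let $\|\nu\|_r$ be the $\ell^2$-norm of the family of masses of the $G_r$-orbits. Write $\langle\cdot,\cdot\rangle_r$ for the associated inner product.

\subsection{Random matrix products}
Let $\omega=(s_1,s_2,\dots)$ have law $\PP=\mu^{\otimes\mathbb N}$, and put $w_n=s_n\cdots s_1$. We use the following theorems of Furstenberg, Guivarc'h and Le Page. They hold over every local field; see~\cite[Chs.~4, 10, 13, 14]{BQ} and~\cite{Aoun}.

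\begin{enumerate}
\item[(R1)] Let $V$ be a nontrivial absolutely irreducible $K$-representation of $\G$. By (A1) and (A2), the action of $\Gamma$ on $V$ is strongly irreducible and unbounded. Hence $\frac1n\log(\|w_nu\|/\|u\|)$ converges in probability to a positive constant, uniformly in $u\ne0$.
\item[(R2)] Consider a finitely supported linear random walk $(w_n)$ whose semigroup is strongly irreducible and contains a proximal element. Its first two Lyapunov exponents satisfy $\lambda_1>\lambda_2$. For every $\eps>0$ there is $c>0$ such that
\[
\PP\{|\xi(w_nu)|\le q^{(\lambda_1-\eps)n}\}\ll e^{-cn}
\]
for all vectors $u$ and linear forms $\xi$ of norm one. The stationary measure on projective space is unique, and it gives mass $\ll q^{-cj}$ to the $q^{-j}$-neighborhood of any hyperplane.
\end{enumerate}

Let $\lambda_1>\lambda_2\ge\dots\ge\lambda_d$ be the exponents of $\Ad w_n$; their sum is zero. Apply (R2) to the walk $T\mapsto\Ad(s)T\Ad(s')$ on $\End(\g)$, where $s,s'$ are independent with law $\mu$. Its Zariski closure is the image of $\G\times\G$, by Goursat's lemma, and its top exponent is $2\lambda_1$. We obtain, for even $n$ and all nonzero linear forms $\phi$ on $\End(\g)$,
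\begin{equation}\label{eq:LD}
\PP\{|\phi(\Ad w_n)|\le q^{(\lambda_1-\eps)n}\|\phi\|\}\ll e^{-cn}.
\end{equation}
This uses only (A1) and (A2).

By the multiplicative ergodic theorem~\cite{Rag}, for almost every $\omega$ there is a basis $e_1,\dots,e_d$ of $L$ with $\frac1n\log\|\Ad(w_n)e_i\|\to\lambda_i$. If $\lambda_k>\lambda_{k+1}$, the \emph{Oseledets subspace} $W_k(\omega)=\mathrm{span}(e_{k+1},\dots,e_d)$ does not depend on the choice of basis, and $W_k(\omega)=\Ad(s_1)^{-1}W_k(s_2,s_3,\dots)$. Put
\[
a_i=\lfloor\lambda_in\rfloor,\qquad L_n(\omega)=\bigoplus_i\varpi^{a_i}\oo\, e_i.
\]
The lattice $\Ad(w_n)^{-1}L$ contains $\varpi^{o(n)}L_n(\omega)$, and its volume is comparable to that of $L_n(\omega)$. Therefore
\begin{equation}\label{eq:zeta}
\zeta_n:=\log\,[\Ad(w_n)^{-1}L:\Ad(w_n)^{-1}L\cap L_n(\omega)]
\end{equation}
is $o(n)$ almost surely. It is always $O(n)$.

\subsection{Spectral gap}
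We use property $(\tau)$ in the following form; see \cite[Thms.~1.2 and 4.1]{MT}, and~\cite{Dr} for type $A_1$. There is $c>0$ such that
\[
|\langle gf,f\rangle|\ll q^{dl}\|\Ad g\|^{-c}\|f\|_2^2
\]
for all $g\in G$ and all $G_l$-invariant $f\in L^2(X)$ of mean zero.

Put $Pf(x)=\sum_s\mu(s)f(sx)$. Let $w,w'$ be independent with law $\mu^{*n}$, where $n$ is even. By~\eqref{eq:LD}, $\|\Ad(ww'^{-1})\|\ge q^{\lambda_1n/2}$ outside an event of exponentially small probability. Expanding the square, we get
\begin{equation}\label{eq:gap}
\|P^nf\|_2\ll q^{dl/2}e^{-cn}\|f\|_2
\end{equation}
for such $f$. Since $P$ is a contraction, this holds for odd $n$ as well.

\subsection{Conditioning}
Let $\mathsf p$ be a probability measure on a finite set. For a partition $\mathcal P$, put $I(\mathcal P)(x)=-\log\mathsf p(\mathcal P(x))$, where $\mathcal P(x)$ is the atom of $x$. For a subgroup $B$ of a finite abelian group, $I(B)$ refers to the partition into cosets of $B$.

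\begin{lemma}\label{lem:cond}
Let $\mathcal P$ and $\mathcal P'$ refine $\mathcal B$, and let $T\geq1$. Outside a set of measure at most $1/T$,
\[
I(\mathcal P)-I(\mathcal B)\ge I(\mathcal P\vee\mathcal P')-I(\mathcal P')-\log T.
\]
\end{lemma}

\begin{proof}
The function $\mathsf p(\mathcal P(x))\mathsf p(\mathcal P'(x))\big/\bigl(\mathsf p(\mathcal B(x))\mathsf p(\mathcal P(x)\cap\mathcal P'(x))\bigr)$ has integral at most one. Apply Markov's inequality.
\end{proof}

\section{Construction of a rational frame}\label{sec:frame}

In this section $k$ is large and $r\ge Mk$, where $M$ is a large constant. Call a scalar or matrix \emph{nearly rational} if it is within $q^{-r+O(k)}$ of an $F$-rational one of height $q^{O(k)}$. This property survives a bounded number of additions, multiplications, and divisions by scalars of absolute value at least $q^{-O(k)}$.

\begin{proposition}\label{prop:close}
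There is $\eps>0$ with the following property. Let $\|g\|\le q^k$, and suppose that $\mu^{*k}*\delta_{g\Lambda}$ gives mass at least $q^{-\eps k}$ to some $G_r$-orbit. Then there is a product $w$ of at most $k$ elements of $S$ such that $\Ad((wg)^{-1}s\,wg)$ is nearly rational for all $s\in S$.
\end{proposition}

We need two lemmas. Let $\Gamma_\ell$ be the group generated by the elements $h'^{-1}h$ with $h,h'\in S^\ell$. Both $\Gamma_\ell$ and $s^{-1}\Gamma_\ell s$, for $s\in S$, lie in $\Gamma_{\ell+1}$.

\begin{lemma}\label{lem:sym}
For all large $\ell$, the group $\Gamma_\ell$ is Zariski dense, and one of its generators $h'^{-1}h$ is proximal on $\g$.
\end{lemma}

\begin{proof}
Let $\ell$ be large and even, and fix $h'\in S^\ell$. Put $T=\Ad(h'^{-1}h)$ and $b=\|\Ad h'^{-1}\|$. By~\eqref{eq:LD}, for most $h$ we have
\[
|\tr T|\ge b\,q^{(\lambda_1-o(1))\ell},\qquad\|{\wedge^2}T\|\le b^2q^{(\lambda_1+\lambda_2+o(1))\ell}.
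\]
Thus $|\tr T|^2>\|{\wedge^2}T\|$, which implies that $T$ is proximal. The generating sets increase with $\ell$. The identity components of the Zariski closures of the $\Gamma_\ell$ therefore stabilize at a nontrivial group. This group is normalized by $S$, so it is $\G$.
\end{proof}

\begin{lemma}\label{lem:projective}
Let $a,b\in G$ have norm $q^{O(k)}$. If the linear map $T\mapsto\Ad(a)T\Ad(b)$ on $\End(\g)$ is nearly rational, then so is $\Ad b$.
\end{lemma}

\begin{proof}
The entries of this map are the products of an entry of $\Ad a$ and an entry of $\Ad b$. Let $z$ be a largest entry of $\Ad a$. Then $B=z\Ad b$ is nearly rational. Fix rational $u,u'\in\g$ with $[u,u']\ne0$. We have $[Bu,Bu']=zB[u,u']$ and $\|B[u,u']\|\ge q^{-O(k)}$. Hence $z$ is nearly rational, and so is $z^{-1}B$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:close}]
Fix $\ell$ so that Lemma~\ref{lem:sym} holds for $\ell-1$ and $\ell$. Let $\mu'$ be the law of $h'^{-1}h$, where $h,h'$ are independent with law $\mu^{*\ell}$. By~\eqref{eq:LD} for $\mu'$, there is $\theta\in(0,1)$ such that
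\begin{equation}\label{eq:theta}
\mu'^{*2k}\{w:|\phi(\Ad w)|\le\|\phi\|\}\ll\theta^{4k}\qquad(\phi\ne0).
\end{equation}
We take $\eta$ small in terms of $\ell$ and $\theta$, and then $\eps$ small in terms of $\eta$.

\emph{Step 1: an almost invariant function on a small set.}
Fix an integer $C$ such that conjugation by an element of $S^\ell$, or by its inverse, maps $G_{j+C}$ into $G_j$ for all $j\geq 1$. For every measure $\nu$ on $Y$ and every $h\in S^\ell$,
\begin{equation}\label{eq:mono}
\|h\nu\|_{\rho+3C}\le\|\nu\|_{\rho+2C}\le\|\nu\|_\rho.
\end{equation}
So the numbers $\|\mu^{*(k-j\ell)}*\delta_{g\Lambda}\|^2_{r-3Cj}$, for $0\le j\le k/\ell$, increase with $j$. They lie in $[q^{-2\eps k},1]$. Hence there are $k'\le k$ and $\rho=r-O(k)$ such that $\nu=\mu^{*k'}*\delta_{g\Lambda}$ satisfies
\[
\|\mu^{*\ell}*\nu\|^2_{\rho+3C}\ge(1-\eta)a,\qquad a:=\|\nu\|_\rho^2\ge q^{-2\eps k}.
\]
By~\eqref{eq:mono}, it follows that $\|\nu\|^2_{\rho+2C}\ge(1-\eta)a$, and that $\langle h\nu,h'\nu\rangle_{\rho+3C}\ge(1-O(\eta))a$ for all $h,h'\in S^\ell$.

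In each $G_\rho$-orbit choose a $G_{\rho+2C}$-orbit of largest mass, and keep it if this mass is at least $\eta a$. Let $\nu'$ be the restriction of $\nu$ to the orbits we keep. For $m_1\ge m_2\ge\dots\geq0$ we have $\sum_{i\ge2}m_i^2\le(\sum m_i)^2-\sum m_i^2$. Therefore $\|\nu-\nu'\|^2_{\rho+2C}\le2\eta a$, and
\begin{equation}\label{eq:corr}
\langle h\nu',h'\nu'\rangle_{\rho+3C}\ge(1-O(\eta^{1/2}))a.
\end{equation}
Choose one point of the support of $\nu$ in each orbit we keep, and let $Z$ be the set of these points. Then $|Z|\le\eta^{-1}q^{2\eps k}$. Write each $y\in Z$ as $g_y\Lambda$ with $g_y\in S^{k'}g$. Let $f\in\ell^2(Z)$ be the unit vector proportional to $y\mapsto\nu(G_{\rho+2C}y)$.

For $e=(h,h')$ and $y,y'\in Z$, put $e\cdot y=y'$ if $hy\in G_{\rho+C}h'y'$. This is a partially defined injection of $Z$, whose inverse is given by $(h',h)$. Put $T_e\psi(y)=\psi(e\cdot y)$, with value zero where $e\cdot y$ is undefined. By~\eqref{eq:corr},
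\[
\langle T_ef,f\rangle\ge1-O(\eta^{1/2}).
\]

\emph{Step 2: most pairs can follow many common words.}
Let $\mathcal Q=\EE\,T_e\otimes T_e$, where $e$ has law $\mu^{*\ell}\otimes\mu^{*\ell}$. This is a self-adjoint contraction of $\ell^2(Z\times Z)$. The vector $\Phi=f\otimes f$ satisfies $\langle\mathcal Q\Phi,\Phi\rangle\ge1-O(\eta^{1/2})$. If $\Pi$ is the spectral projection of $\mathcal Q$ for $[\theta^{1/2},1]$, then $\|\Phi-\Pi\Phi\|=O(\eta^{1/4})$.

Call a pair $(y,y')$ \emph{good} if $\mathcal Q^{2k}1(y,y')\ge\theta^{2k}$. Let $\Psi$ be the restriction of $\Phi$ to the pairs which are not good. Then
\[
\|\Pi\Psi\|^2\le\theta^{-k}\langle\mathcal Q^{2k}\Psi,\Psi\rangle\le\theta^k|Z|^2,
\]
which tends to zero as $k\to\infty$, because $\eps$ is small. Hence
\[
\|\Psi\|^2=\langle\Phi,\Psi\rangle\le\|\Phi-\Pi\Phi\|+\|\Pi\Psi\|=O(\eta^{1/4}).
\]
So $\Phi-\Psi$ and all the vectors $(T_e\otimes1)(\Phi-\Psi)$ are within $O(\eta^{1/8})$ of $\Phi$. Their supports therefore have a common point $(y_0,y_1)$. This means that $(y_0,y_1)$ is good, and that $(e\cdot y_0,y_1)$ is defined and good for every $e$.

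\emph{Step 3: good pairs are nearly commensurable.}
Let $(y,y')$ be good. Sort the words which can be followed from both points according to their endpoints. We find $z,z'\in Z$, and a set of $\mu'^{*2k}$-measure at least $\theta^{2k}|Z|^{-2}\ge\theta^{3k}$ whose elements $w$ satisfy
\[
wy\in G_{r-O(k)}z,\qquad wy'\in G_{r-O(k)}z'.
\]
For such $w$, both $g_z^{-1}wg_y$ and $g_{z'}^{-1}wg_{y'}$ are within $q^{-r+O(k)}$ of elements of $\Lambda$ of norm $q^{O(k)}$. Their images under $\Ad$ are thus nearly rational.

By~\eqref{eq:theta}, we may choose $d^2$ such elements $w$ in succession, so that each $\Ad w$ has distance at least one from the span of its predecessors. The corresponding matrices $\Ad(g_z^{-1}wg_y)$ form a basis of $\End(\g)$ with determinant $\gg1$. The map
\[
T\mapsto\Ad(g_{z'}^{-1}g_z)\,T\,\Ad(g_y^{-1}g_{y'})
\]
sends this basis to the matrices $\Ad(g_{z'}^{-1}wg_{y'})$, so it is nearly rational. By Lemma~\ref{lem:projective}, $\Ad(g_y^{-1}g_{y'})$ is nearly rational.

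\emph{Step 4: conclusion.}
Put $b=g_{y_0}$. By Steps 2 and 3, $\Ad(b^{-1}g_{e\cdot y_0})$ is nearly rational for every $e=(h,h')$. Moreover, $h'^{-1}hy_0\in G_\rho(e\cdot y_0)$. Hence $\Ad(b^{-1}\gamma b)$ is nearly rational for each generator $\gamma$ of $\Gamma_\ell$, and so for each fixed $\gamma\in\Gamma_\ell$.

By Burnside's theorem, there are $\gamma_i\in\Gamma_{\ell-1}$ such that the $\Ad\gamma_i$ form a basis of $\End(\g)$. For $s\in S$, both $\gamma_i$ and $s^{-1}\gamma_is$ belong to $\Gamma_\ell$. Thus conjugation by $\Ad(b^{-1}sb)$ is nearly rational. Lemma~\ref{lem:projective} completes the proof.
\end{proof}

\section{Deduction of Theorem \ref{thm:point} from Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:point}]
We may assume that $k$ is large. Let $\nu=\mu^{*k}*\delta_x$. If $c_{2r}(\nu)\ge q^{-\eps k}$, then Proposition~\ref{prop:close}, applied with $2r$ in place of $r$, gives (2). Otherwise we apply Theorem~\ref{thm:main} to $\nu$ at scale $2r$. On the support of $\nu$ we have $\hgt\le q^{O(k)}\le q^{2r}$, so we obtain (1).
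\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
Take $r=M'k$, where $M'$ is a large constant, and suppose that alternative (2) of Theorem~\ref{thm:point} holds. In the first case of the corollary, $\tr\Ad\gamma$ is then nearly rational. In the second case, $\Ad\Gamma$ contains a rational basis of $\End(\g)$, so conjugation by $\Ad(wg)$ is nearly rational. By Lemma~\ref{lem:projective} the same holds for $\Ad(wg)$, and hence for $\Ad g$.

For large $M'$ and $k$, both conclusions contradict the Diophantine hypothesis. So alternative (1) holds with $k=\lfloor n/(AM')\rfloor$, provided $\|g\|\le q^k$. In the first case we choose $g$ with $\|g\|=\hgt(x)$. If $\|g\|>q^k$, the asserted bound is trivial for small $\kappa$.
\end{proof}

\section{Projections along Oseledets subspaces}\label{sec:proj}

The goal of this section is the following multislicing estimate. For given $n$, put $\mathcal J=\{a_1,\dots,a_d,\lfloor(a_1+a_2)/2\rfloor\}$.

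\begin{proposition}\label{prop:slice}
For every $\alpha_0>0$ there are $c>0$ and a sequence $\eta_n\to0$ with the following property. Let $\alpha\in[\alpha_0,1-\alpha_0]$, and let $\mathsf p$ be a probability measure on $\varpi^{a_d}L/\varpi^{a_1}L$. Then
\[
\mathsf p(x+L_n(\omega))\le q^{-cn}\max_{j\in\mathcal J}q^{\alpha dj}\,\mathsf p(x+\varpi^jL)
\]
for all $(\omega,x)$ outside a set of $\PP\otimes\mathsf p$-measure at most $\eta_n$.
\end{proposition}

We first treat one layer at a time. Put $M_m=L/\varpi^mL$ and $m'=\lfloor m/2\rfloor$. Fix $k$ with $\lambda_k>\lambda_{k+1}$, and put $\beta=k/d$. We also write $W_k(\omega)$ for the image of $W_k(\omega)\cap L$ in $M_m$. For $\A\subset M_m$ put $\A(\omega,x)=\A\cap(x+W_k(\omega))$.

\begin{proposition}\label{prop:proj}
Let $x$ be uniform in $\A\subset M_m$ and independent of $\omega$. The following bounds hold with probability tending to one as $m\to\infty$, uniformly in $\A$.
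\begin{enumerate}
\item For every fixed $\eps>0$, we have $|\A(\omega,x)|\le q^{\eps m}|\A|^{1-\beta}$.
\item Let $k=1$ and $\delta>0$. Suppose that every coset of $\varpi^{m'}L$ contains at most $q^{-\delta m}\min(|\A|,q^{d(m-m')})$ points of $\A$. Then $|\A(\omega,x)|\le q^{-cm}|\A|^{1-\beta}$, where $c>0$ depends only on $\delta$ and $\mu$.
\end{enumerate}
\end{proposition}

\subsection{No layer loses dimension}
We use the following principle. If a function on subspaces, or on the subgroups of a finite abelian group, is supermodular, then the sum of two maximizers is a maximizer. So there is a largest maximizer, and it is fixed by every symmetry of the function. Compare the submodular inequality in~\cite{BH2}.

\begin{lemma}\label{lem:semistable}
Let $N=d^2+1$. For almost every $(\omega_1,\dots,\omega_N)$, every subspace $E\subset\g$ satisfies
\begin{equation}\label{eq:ss}
\frac1N\sum_i\dim(E\cap W_k(\omega_i))\le(1-\beta)\dim E.
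\end{equation}
\end{lemma}

\begin{proof}
Consider the irreducible $\bar K$-subvarieties of the Grassmannian which contain $W_k(\omega)$ with positive probability and have least possible dimension. Two of them meet in a null set, so finitely many have maximal mass. By stationarity, $S$ permutes these. By (A1) and connectedness, each is $\G$-invariant. Let $Z$ be one of them. The event $W_k(\omega)\in Z$ is shift invariant, so it has probability one. Proper closed subsets of $Z$ are null, and by Fubini's theorem so are those of $Z^N$.

Condition~\eqref{eq:ss}, imposed for all $E$ over an algebraically closed field, is Zariski open in $Z^N$. It therefore suffices to check it for independent generic points $W^1,\dots,W^N$ of $Z$ over a large algebraically closed field.

Put $\iota(E)=\min_{W\in Z}\dim(E\cap W)$. The minimum is attained on a dense open set, so $\iota(E)-(1-\beta)\dim E$ is supermodular. Its largest maximizer is $\G$-invariant, and so is zero or the whole space. Thus $\iota(E)\le(1-\beta)\dim E$ for all $E$.

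Now let $E$ be the largest maximizer of $\frac1N\sum\dim(E\cap W^i)-(1-\beta)\dim E$. Every permutation of the $W^i$ is induced by a field automorphism. Hence $\dim(E\cap W^i)$ does not depend on $i$. The field of definition of $E$ has transcendence degree less than $N$ over $\bar K$, so some $W^i$ remains generic over it. For this $i$ we have $\dim(E\cap W^i)=\iota(E)$. The maximum is therefore at most zero.
\end{proof}

The next lemma is a Brascamp--Lieb inequality. The reduction to subgroups is known~\cite{Ch}; we prove it by the doubling argument of~\cite{GN}. The compactness argument follows~\cite{BCCT}.

\begin{lemma}\label{lem:BL}
Assume~\eqref{eq:ss}, and let $\pi_i:L\to\oo^k$ be surjective with kernel $L\cap W_k(\omega_i)$. There is $C=C(\omega_1,\dots,\omega_N)$ such that, for all $m$ and all nonempty $B\subset M_m$,
\[
\beta\log|B|\le\frac1N\sum_i\log|\pi_iB|+C.
\]
\end{lemma}

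\begin{proof}
Write $\mathsf H$ for entropy. It suffices to bound $\Theta(\mathsf x)=\beta\mathsf H(\mathsf x)-\frac1N\sum\mathsf H(\pi_i\mathsf x)$ over random elements $\mathsf x$ of $M_m$. Among the maximizers choose one of largest entropy, and let $\mathsf x'$ be an independent copy. Conditioning reduces entropy, so the chain rule gives
\[
2\Theta(\mathsf x)\le\Theta(\mathsf x+\mathsf x')+\Theta(\mathsf x\mid\mathsf x+\mathsf x').
\]
Here the last term is the average of $\Theta$ over the conditional laws. Thus $\mathsf x+\mathsf x'$ is a maximizer, and $\mathsf H(\mathsf x+\mathsf x')=\mathsf H(\mathsf x)$. It follows that $\mathsf x$ is uniform on a coset of a subgroup.

On subgroups, $\Theta(V)=\frac1N\sum\log|V\cap\ker\pi_i|-(1-\beta)\log|V|$ is supermodular. Its largest maximizer $V$ is $\oo^\times$-invariant, so it is an $\oo$-module. Thus $V$ is spanned by the vectors $\varpi^{b_j}u_j$, where $(u_j)$ is a basis of $L$ and $0\le b_1\le\dots\le b_d\le m$.

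Let $J_i$ be the set of $j$ such that $\pi_iu_j$ is not in the $K$-span of $\pi_iu_1,\dots,\pi_iu_{j-1}$. By~\eqref{eq:ss}, we have $\frac1N\sum_i|J_i\cap[1,l]|\ge\beta l$ for all $l$. Moreover,
\[
\log|\pi_iV|\ge\sum_{j\in J_i}(m-b_j)-\val\det(\pi_iu_j)_{j\in J_i}.
\]
Summation by parts bounds $\Theta(V)$ by the largest valuation of these determinants. For all bases near $(u_j)$, the same sets $J_i$ give the same bound. The set of bases of $L$ is compact, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:proj}(1)]
Suppose that the bound fails with probability at least $\eta$. Given $\omega_1,\dots,\omega_N$, let $B$ be the set of $x\in\A$ for which it fails for every $\omega_i$. By Jensen's inequality, $\EE|B|\ge\eta^N|\A|$. So we may choose the $\omega_i$ such that $|B|\gg_\eta|\A|$ and the constant of Lemma~\ref{lem:BL} is $O_\eta(1)$. But $|\pi_iB|\le q^{-\eps m}|\A|^\beta$ for all $i$. Hence $m=O_{\eps,\eta}(1)$.
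\end{proof}

\subsection{The last layer gains dimension}
Combining the Balog--Szemer\'edi--Gowers theorem~\cite[\S2.5]{TV} with~\cite[Thm.~1.1]{GGMT} gives the following.

\begin{enumerate}
\item[(PFR)] Let $Z$ be a finite subset of an $\mathbb F_p$-vector space, and let $T\ge2$. Suppose that $z_1+z_2=z_3+z_4$ has at least $|Z|^3/T$ solutions in $Z$. Then some coset of a subgroup of order at most $|Z|$ contains at least $T^{-O_p(1)}|Z|$ points of $Z$.
\end{enumerate}

We represent hyperplanes in $\g$ by surjective linear forms $\xi:L\to\oo$. The law $\sigma$ of $W_1(\omega)$ is stationary for $\xi\mapsto\xi\circ\Ad s$. By (R2), there is $\kappa_1\in(0,1]$ such that
\begin{equation}\label{eq:holder}
\sigma\{\xi:|\xi(u)|\le q^{-j}\|u\|\}\ll q^{-\kappa_1j}\qquad(u\ne0).
\end{equation}
Let $\xi_1,\dots,\xi_d,\xi,\xi'$ be in general position, with $\xi=\sum b_i\xi_i$ and $\xi'=\sum b_i'\xi_i$. Their \emph{cross-ratio} is $b_1b_2'/(b_2b_1')$. It is a projective invariant.

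\begin{lemma}\label{lem:cross}
The cross-ratios of tuples in the support of $\sigma$ generate a dense subfield of $K$. Each of them is a limit of cross-ratios of tuples in any given set $Z$ with $\sigma(Z)>0$.
\end{lemma}

\begin{proof}
Let $K_0$ be the closed subfield they generate. Use coordinates given by a projective frame in $\operatorname{supp}\sigma$. Since $\sigma$ charges no hyperplane, all points of $\operatorname{supp}\sigma$ are $K_0$-rational. The set $S$ maps $\operatorname{supp}\sigma$ into itself. Hence, for $\gamma\in\Gamma$, the transpose of $\Ad\gamma$ equals $z_\gamma T_\gamma$ with $z_\gamma\in K^\times$ and $T_\gamma\in\mathrm{GL}_d(K_0)$.

Suppose that $\gamma$ is regular semisimple, and that for no root $\chi$ is $\chi(\gamma)^2$ a root of unity of order at most $d$. Then $1$ is the only eigenvalue $e$ of $\Ad\gamma$ for which the spectrum is invariant under $y\mapsto e^2/y$. The eigenvalue $z_\gamma^{-1}$ of $T_\gamma$ is characterized in the same way. It is separable over $K_0$, because $T_\gamma$ is diagonalizable over $\bar K$. So $z_\gamma\in K_0$.

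The conditions on $\gamma$ define a nonempty Zariski open set. Every element of $\Gamma$ is therefore a quotient of two such elements, and $z_\gamma\in K_0$ for all $\gamma$. Now (A3) gives $K_0=K$.

For the second claim, note that
\[
\sigma\{\xi:\xi\circ\Ad w_n\in Z\}=\PP(W_1(\omega)\in Z\mid s_1,\dots,s_n).
\]
By martingale convergence, this takes values arbitrarily close to one. So some projective image of $Z$ meets each of finitely many prescribed open sets of positive measure.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:proj}(2)]
Fix a small $c>0$. Suppose that the bound fails with probability at least $\eta>0$, along a sequence of sets $\A\subset M_m$ with $m\to\infty$. In this proof, \emph{bounded} means bounded along the sequence. The constants in $O(cm)$ do not depend on $c$ or $\eta$; bounded terms are absorbed by taking $m$ large. We write $a\lesssim b$ for $a\le q^{O(cm)}b$.

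Call a tuple of forms \emph{spread} if the wedge product of any $d$ or fewer of them has norm bounded below. By~\eqref{eq:holder}, finitely many spread tuples can be extended simultaneously by a form from any set whose measure is bounded below.

\emph{Step 1: a subgroup with small projections.}
Write $|\A|=Q^d$. Let $\A_\xi$ be the union of the fibers of $\xi$ in $\A$ which have more than $q^{-cm}Q^{d-1}$ points. Then $|\xi(\A_\xi)|\le q^{cm}Q$. Let $\A'$ be the set of $x\in\A$ with $\sigma\{\xi:x\in\A_\xi\}\ge\eta/2$. Then $|\A'|\ge\eta|\A|/2$. By averaging, there is a spread tuple $\xi_0,\dots,\xi_d$ such that $B=\A'\cap\bigcap_i\A_{\xi_i}$ has $\gtrsim Q^d$ points. We have $\sum b_i\xi_i=0$ for some $b_i\in\oo$ of bounded valuation.

Fix $i\in\{1,\dots,d\}$. After discarding at most half of $B$, every nonempty fiber of $b_i\xi_i$ in $B$ has $\gtrsim Q^{d-1}$ points. The sets $Z_j=b_j\xi_j(B)\subset\oo/\varpi^m\oo$ have $\lesssim Q$ points, and $z_0+\dots+z_d=0$ has $\gtrsim Q^d$ solutions with $z_j\in Z_j$. Fix suitable values for all variables except $z_i$ and two others, and apply the Cauchy--Schwarz inequality twice. We find that $Z_i$ contains $\gtrsim Q^3$ additive quadruples. By (PFR), $b_i\xi_i$ maps $\gtrsim Q^d$ points of $B$ into a coset of a subgroup of order $\lesssim Q$. Replace $B$ by the set of these points.

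We do this for $i=1,\dots,d$ in turn. In the end, $B\subset\A'$ lies in a coset of a subgroup $\V\subset M_m$, and
\[
Q^d\lesssim|B|\le|\V|\lesssim Q^d.
\]
Since $B\subset\A'$, the set $E$ of forms $\xi$ with $|B\cap\A_\xi|\ge\eta|B|/4$ has $\sigma(E)\ge\eta/4$. A homomorphism cannot decrease the density of a subset of a coset. Hence
\[
|\xi(\V)|\lesssim Q\qquad(\xi\in E).
\]

\emph{Step 2: cross-ratios almost preserve a subgroup of $K$.}
Replace $\V$ by its preimage in $L$. For compact open subgroups $V,V'\subset K$, put $\Delta(V,V')=\log[V:V\cap V']$. This satisfies the triangle inequality. Write $V\approx V'$ if $\Delta(V,V')$ and $\Delta(V',V)$ are both $O(cm)$.

Let $\xi_1,\dots,\xi_d,\xi\in E$ be any spread tuple. Write $\xi=\sum b_i\xi_i$ and $V_i=\xi_i(\V)$. Comparing sizes, we see that the image of $\V$ in $\prod V_i$ has index $\lesssim1$, and that $[V_i:\varpi^m\oo]\gtrsim Q$. Thus $\xi(\V)$ has index $\lesssim1$ in $\sum b_iV_i$, and
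\begin{equation}\label{eq:comm}
b_iV_i\approx\xi(\V)\qquad(1\le i\le d).
\end{equation}

Fix $\xi_*\in E$, and put $V=\xi_*(\V)$. Given $\xi\in E$, apply~\eqref{eq:comm} to $\xi$ and to $\xi_*$ with the same $\xi_1,\dots,\xi_d$. This shows that $\xi(\V)\approx bV$ for some $b$ of bounded valuation. Put $\mathsf n(z)=\Delta(zV,V)$ for $z\in K$, with $\mathsf n(0)=0$. Then
\begin{equation}\label{eq:ring}
\mathsf n(z\pm z'),\ \mathsf n(zz')\le\mathsf n(z)+\mathsf n(z'),\qquad\mathsf n(z^{-1})=\mathsf n(z)+\val z.
\end{equation}
By~\eqref{eq:comm}, $\mathsf n(z)=O(cm)$ whenever $z$ is the cross-ratio of a spread tuple in $E$.

Pass to a subsequence along which the closed sets $E$ converge to a set $Z$ in the Hausdorff metric. Then $\sigma(Z)\ge\eta/4$. By Lemma~\ref{lem:cross}, there are two rational functions over $\mathbb F_p$ whose values at certain cross-ratios from $\operatorname{supp}\sigma$ are a uniformizer, and a unit whose residue generates $\mathbb F_q$. These functions depend only on $\mu$. Both properties persist when the arguments are perturbed. By the same lemma, we may take the arguments to be cross-ratios from $Z$, and hence cross-ratios of spread tuples in $E$. By~\eqref{eq:ring}, we obtain a uniformizer $z_1$, and a unit $z_2$ whose residue generates $\mathbb F_q$, with
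\[
\mathsf n(z_1),\ \mathsf n(z_2)=O(cm).
\]

\emph{Step 3: the graded pieces of $V$.}
Let $V^{(j)}\subset\mathbb F_q$ be the reduction of $\varpi^{-j}V\cap\oo$, and let $\mathcal I=\{j:V^{(j)}=\mathbb F_q\}$. The index of one compact open subgroup of $K$ in another is the product of the indices of their graded pieces. The bound on $\mathsf n(z_2)$ therefore shows that $V^{(j)}$ is $0$ or $\mathbb F_q$, except for $O(cm)$ values of $j$. Similarly, if
\[
\mathsf d(l)=\#\{j\in\mathcal I:j+l\notin\mathcal I\},
\]
then $\mathsf d(\val z)=O(\mathsf n(z))$. In particular, $\mathsf d(1)=O(cm)$. The function $\mathsf d$ is subadditive.

We claim that $\mathsf d(l)=O(cm)$ for all $l$ beyond a bounded threshold. We prove this by adding valuations, as in~\cite{SG}. Fix a spread $(d+1)$-tuple in $E$. Let $\xi'$ range over a subset of $E$, of measure at least $\eta/8$, on which the extended tuple is uniformly spread. The resulting cross-ratios form a bounded set. By~\eqref{eq:holder}, this set meets $\gg_\eta q^{\kappa_1j}$ balls of radius $q^{-j}$. Let $J$ consist of $0$, $1$ and the nonnegative valuations of its nonzero differences. Then $\mathsf d=O(cm)$ on $J$, and
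\[
|J\cap[0,j)|\ge\kappa_1j/2
\]
for all $j$ beyond a bounded threshold.

Put $h=\lceil4/\kappa_1\rceil$. For large $l$ there is $l_0\in J$ with $\kappa_1l/(8h)\le l_0\le l/h$. The set $J\cap[0,l_0)$ contains $0$ and $1$, and it has density at least $\kappa_1/2$ in $\mathbb Z/l_0\mathbb Z$. By Kneser's theorem~\cite[\S5.1]{TV}, its $h$-fold sum is the whole group. So $l$ is a sum of $h$ elements of this set and at most $8h/\kappa_1$ copies of $l_0$. This proves the claim. Summing over $l\le m$, we get
\begin{equation}\label{eq:inv}
|\mathcal I\cap[0,m')|\cdot|[m',m)\setminus\mathcal I|\le\sum_{l\le m}\mathsf d(l)=O(cm^2).
\end{equation}

\emph{Step 4: contradiction.}
By Steps 2 and 3, for $j=m'$ and $j=m$ the image of $\V$ in $L/\varpi^jL$ has order $q^{d|\mathcal I\cap[0,j)|+O(cm)}$. By hypothesis, $B$ meets $\gtrsim q^{\delta m}$ cosets of $\varpi^{m'}L$. So the first factor in~\eqref{eq:inv} is at least $\delta m/d-O(cm)$.

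Also, some coset of $\varpi^{m'}L$ contains $\gtrsim q^{d|\mathcal I\cap[m',m)|}$ points of $B$. By hypothesis it contains at most $q^{d(m-m')-\delta m}$. So the second factor is at least $\delta m/d-O(cm)$ as well. This contradicts~\eqref{eq:inv} if $c$ is small in terms of $\delta$.
\end{proof}

\subsection{Combining the layers}

\begin{proof}[Proof of Proposition~\ref{prop:slice}]
We first restate Proposition~\ref{prop:proj} for a probability measure $\mathsf p$ on $M_m$. Partition $M_m$ into classes according to the integer parts of $I(0)$ and $I(\varpi^{m'}L)$. Outside a set of measure $o(1)$, we have $I(0)\le(d+1)m$, and the class $\A$ of $x$ has mass at least $m^{-3}$. On $\A$ the measure $\mathsf p$ is uniform up to a factor $q$, and $\log|\A|=I(0)+O(\log m)$. Apply Lemma~\ref{lem:cond} with $\mathcal B$ trivial and $T=m$. Outside a further set of measure $o(1)$,
\[
I(W_k(\omega))\ge\log\bigl(|\A|/|\A(\omega,x)|\bigr)-O(\log m).
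\]
Proposition~\ref{prop:proj} now gives the following, with probability $1-o(1)$ uniformly in $\mathsf p$. First,
\begin{equation}\label{eq:sub}
I(W_k(\omega))\ge\tfrac kdI(0)-\eps m.
\end{equation}
Second, if $k=1$ and
\begin{equation}\label{eq:regular}
I(\varpi^{m'}L)\ge2\delta m,\qquad I(0)-I(\varpi^{m'}L)\le d(m-m')-2\delta m,
\end{equation}
then the term $-\eps m$ in~\eqref{eq:sub} may be replaced by $+cm/2$. We take $\delta=\alpha_0/4$.

Now let $\mathsf p$ be as in the proposition. Write $L_n=L_n(\omega)$ and $I_j=I(\varpi^jL)$. Let $\lambda_k>\lambda_{k+1}$, and put $b=a_{k+1}$ and $b'=a_k$. Then
\[
(L_n+\varpi^{b'}L)\cap\varpi^bL=(W_k(\omega)\cap\varpi^bL)+\varpi^{b'}L.
\]
Apply Lemma~\ref{lem:cond}, with $T=n$, to the partitions into cosets of $L_n+\varpi^{b'}L$, of $\varpi^bL$, and of $L_n+\varpi^bL$. Then apply~\eqref{eq:sub} to the conditional measures on the cosets of $\varpi^bL$, with $m=b'-b$. With probability $1-o(1)$, we obtain
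\[
I(L_n+\varpi^{b'}L)-I(L_n+\varpi^bL)\ge\tfrac kd(I_{b'}-I_b)-O(\eps n).
\]
Summing over $k$ gives
\begin{equation}\label{eq:sum}
I(L_n)\ge\frac1d\sum_iI_{a_i}-O(\eps n).
\end{equation}

Let $\Phi=\min_{j\in\mathcal J}(I_j-\alpha dj)$. We must bound $I(L_n)-\Phi$ below by a positive multiple of $n$. We have $I_{a_i}\ge\Phi+\alpha da_i$ and $\sum a_i=O(1)$, and $\eps$ is arbitrarily small. So it suffices to improve either~\eqref{eq:sum} or one of the bounds on $I_{a_i}$ by a fixed multiple of $n$.

Let $m=a_1-a_2\gg n$. If~\eqref{eq:regular} holds in the layer $k=1$, then~\eqref{eq:sum} improves by $cm/2$. If the first condition in~\eqref{eq:regular} fails, then
\[
I_{a_2}>I_{a_2+m'}-2\delta m\ge\Phi+\alpha da_2+(\alpha dm'-2\delta m).
\]
If the second fails, then
\[
I_{a_1}>I_{a_2+m'}+d(m-m')-2\delta m\ge\Phi+\alpha da_1+\bigl((1-\alpha)d(m-m')-2\delta m\bigr).
\]
Since $d\ge3$, in both cases the last term is at least $\alpha_0m-O(1)$.
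\end{proof}

\section{Non-divergence of random trajectories}

We show that the walk stays away from the cusps of $Y$ and from the diagonal of $Y\times Y$. The drift functions are modeled on those of Eskin and Margulis~\cite{EM} and of Benoist and Quint~\cite{BQ1}.

\begin{lemma}\label{lem:cusp}
There is $\delta_1>0$ such that $\EE\hgt(w_nx)^{\delta_1}\ll e^{-cn}\hgt(x)^C+1$ for all $x\in X$ and $n\ge0$.
\end{lemma}

\begin{proof}
If $\G$ is $F$-anisotropic, then $X$ is compact and there is nothing to prove. Otherwise let $\mathbf T$ be a maximal $F$-split torus, with simple roots $\alpha_i$. By reduction theory~\cite{Har,Spr}, every $x\in X$ can be written as $ba\G(F)$, where $b$ lies in a fixed compact set, $a\in\mathbf T(K)$, and $t_i:=-\log|\alpha_i(a)|\ge0$ for all $i$. By strong approximation, $\log\hgt(x)\ll1+\max t_i$.

For each $i$ there is an absolutely irreducible $F$-representation with a rational highest weight vector $u_i$, whose line has as its stabilizer the standard maximal parabolic attached to $\alpha_i$; see~\cite[\S12]{BT}. The $\mathbf T$-weight of $u_i$ is a positive multiple of the $i$-th fundamental weight. Write it as $m_i\chi_i$, where $m_i>0$ and $\chi_i$ is a convex combination of simple roots in which $\alpha_i$ occurs. Every other weight has the form $m_i\chi_i-\sum n_j\alpha_j$, with $n_j\geq0$ and $n_i\ge1$. Using adelic norms, put
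\[
h_i(g\G(F))=-\frac1{m_i}\log\min_{\gamma\in\G(F)}\|g\gamma u_i\|_{\mathbb A},\qquad h=\max_ih_i.
\]

Take $g=ba$, and apply the product formula to the weight components of $\gamma u_i$. This gives $h_i(x)=-\log|\chi_i(a)|+O(1)$. It also shows that every $\gamma u_i$ outside the line $Fu_i$ satisfies
\begin{equation}\label{eq:unique}
\|g\gamma u_i\|_{\mathbb A}\gg q^{t_i}\|gu_i\|_{\mathbb A}.
\end{equation}
In particular, $c\log\hgt-C\le h\le C\log\hgt+C$, the upper bound being clear from the definition.

Distinct simple roots have nonpositive inner product. Hence $\alpha_i=b_i\chi_i-\sum_{j\ne i}b_{ij}\chi_j$ with $b_{ij}\ge0$, and our normalization gives $b_i-\sum_{j\ne i}b_{ij}=1$. Therefore
\begin{equation}\label{eq:root}
t_i\ge h(x)-b_i(h(x)-h_i(x))-O(1).
\end{equation}

Fix a large $n$. Each $h_i$ changes by at most $Cn$ under $w_n$. If $h_i(x)<h(x)-2Cn$, then $h_i(w_nx)\le h(x)-Cn$. Consider the remaining indices $i$, and suppose that $h(x)$ is large in terms of $n$. By~\eqref{eq:unique} and~\eqref{eq:root}, the minimum defining $h_i$ is attained on the same line at $x$ and at $w_nx$. By (R1), we then have $h_i(w_nx)\le h_i(x)-cn$ with probability close to one.

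It follows that $\EE h(w_nx)\le h(x)-1$ whenever $h(x)$ is large. The increments are bounded, so for small $\delta>0$ and all $x$,
\[
\EE q^{\delta h(w_nx)}\le(1-c)q^{\delta h(x)}+C.
\]
Iterating this inequality proves the lemma.
\end{proof}

For $y\ne y'$ in $Y$, let $\dep(y,y')$ be the largest $r\ge1$ with $y'\in G_ry$, or zero if there is no such $r$.

\begin{lemma}\label{lem:diag}
There is $\delta_2\in(0,1)$ such that, for all $y\neq y'$ and $n\ge0$,
\[
\EE q^{\delta_2\dep(w_ny,w_ny')}\ll e^{-cn}\bigl(q^{\delta_2\dep(y,y')}+\hgt(y)^C\bigr)+1.
\]
\end{lemma}

\begin{proof}
By (R1), we may fix $n$ such that $\EE\log\|\Ad(w_n)u\|\ge1$ for all unit vectors $u\in\g$. Suppose that $\dep(y,y')\ge C(1+\log\hgt(y))$, with $C$ large. By~\eqref{eq:lin} and~\eqref{eq:free}, there is a unit vector $u$, depending only on $(y,y')$, such that
\[
\dep(w_ny,w_ny')=\dep(y,y')-\log\|\Ad(w_n)u\|.
\]
In the opposite case, $\dep(w_ny,w_ny')\ll1+\log\hgt(y)$. So for small $\delta_2$ we have, in both cases,
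\[
\EE q^{\delta_2\dep(w_ny,w_ny')}\le(1-c)q^{\delta_2\dep(y,y')}+C\hgt(y)^{\delta_1}.
\]
Now iterate, and apply Lemma~\ref{lem:cusp}.
\end{proof}

\section{Dimension of the measure \texorpdfstring{$\mu^{*n}*\nu$}{}}

In this section we raise the dimension of $\mu^{*n}*\nu$ close to $d$, and then prove Theorem~\ref{thm:main}.

\subsection{A contraction inequality}
For a finite measure $\nu$ on $Y$, and parameters $\alpha,\tau>0$, put
\[
\mathcal E_\rho(\nu)=\int\bigl(q^{\alpha d\rho}\nu(G_\rho y)\bigr)^\tau d\nu(y)=q^{\tau\alpha d\rho}\sum_{G_\rho\text{-orbits }O}\nu(O)^{1+\tau}.
\]

\begin{lemma}\label{lem:contract}
For every $\alpha_0>0$ there are $n_0$, $D$ and $\tau>0$ with the following property. Let $\alpha\in[\alpha_0,1-\alpha_0]$, let $\rho$ be large, and suppose that $G_{\rho-D}$ acts freely on the orbit of $\nu$-almost every point. Then
\[
\mathcal E_\rho(\mu^{*n_0}*\nu)\le\tfrac12\max_{|j|\le D}\mathcal E_{\rho+j}(\nu).
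\]
\end{lemma}

\begin{proof}
Given $n$, let $D$ be a large multiple of $n$. Let $B_\omega\subset G_{\rho+a_d}$ be the subgroup which corresponds to $L_n(\omega)$ under~\eqref{eq:lin}. By~\eqref{eq:zeta}, each orbit of $w_n^{-1}G_\rho w_n$ splits into at most $q^{\zeta_n}$ pieces, each contained in a $B_\omega$-orbit. Convexity and H\"older's inequality give
\[
\mathcal E_\rho(\mu^{*n}*\nu)\le\EE\,\mathcal E_\rho(w_n\nu)\le\EE\int\bigl(q^{\zeta_n+\alpha d\rho}\nu(B_\omega y)\bigr)^\tau d\nu(y).
\]
Apply Proposition~\ref{prop:slice} to the conditional measure on each $G_{\rho+a_d}$-orbit, and recall that $\zeta_n=o(n)$ almost surely. Outside a proportion $\eta_n'\to0$ of the pairs $(\omega,y)$ in each orbit, the integrand is at most
\[
q^{-c\tau n/2}\sum_{j\in\mathcal J}\bigl(q^{\alpha d(\rho+j)}\nu(G_{\rho+j}y)\bigr)^\tau.
\]
For all pairs it is at most $q^{C\tau n}\bigl(q^{\alpha d(\rho+a_d)}\nu(G_{\rho+a_d}y)\bigr)^\tau$, which is constant on the orbit. Hence
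\[
\mathcal E_\rho(\mu^{*n}*\nu)\le\bigl((d+1)q^{-c\tau n/2}+\eta_n'q^{C\tau n}\bigr)\max_{|j|\le D}\mathcal E_{\rho+j}(\nu).
\]
Fix the product $\tau n$ so that the first term in the bracket is at most $1/4$. Then take $n=n_0$ so large that the second is at most $1/4$.
\end{proof}

\subsection{Raising the dimension}
Let $1\le N_0\le r$. Let $\nu$ be a probability measure on $X$ such that
\begin{equation}\label{eq:hyp}
\nu\{\hgt\le q^r\}=1,\qquad c_r(\nu)\le2q^{-N_0}.
\end{equation}
Put $\nu_n=\mu^{*n}*\bar\nu$. By convexity, $\|\nu_n\|_\rho^2\le\EE\|w_n\bar\nu\|_\rho^2$. The pairs $(y,y')$ with $y'\in G_ry$ have $\bar\nu\otimes\bar\nu$-measure at most $c_r(\nu)$, and Lemma~\ref{lem:diag} applies to all other pairs. Together with Lemma~\ref{lem:cusp}, this shows that for $n\ge Cr$,
\begin{equation}\label{eq:start}
\int\hgt^{\delta_1}d\nu_n\ll1,\qquad\|\nu_n\|_\rho^2\ll q^{-\delta_2\rho}\quad(1\le\rho\le N_0).
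\end{equation}

\begin{proposition}\label{prop:boot}
Let $\alpha\in(0,1)$ and $\eps>0$. There are $A,\kappa>0$ and an integer $j\geq0$, independent of $\nu$, $r$ and $N_0$, with the following property. Put $N=\lfloor2^{-j}N_0\rfloor$. For every $n\ge Ar$ there is a measure $\nu'\le\nu_n$, of mass $1-O(q^{-\kappa N})$, such that
\begin{equation}\label{eq:frost}
\nu'(G_\rho y)\le q^{\eps N-\alpha d\rho}\qquad(y\in Y,\ 1\le\rho\le N).
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $N_0$ is large. For $\alpha\le\delta_2/d$, remove all orbits which violate~\eqref{eq:frost}. By~\eqref{eq:start}, their total mass is $O(Nq^{-\eps N})$.

Fix $\alpha_0\le\delta_2/d$, and let $n_0,D,\tau$ be given by Lemma~\ref{lem:contract}. Choose $\beta>0$ with $4\tau\beta dD<\log2$. Suppose that the proposition holds for some $\alpha\ge\alpha_0$ and all $\eps$. We will prove it for $\alpha'=\min(\alpha+\beta,1-\alpha_0)$ and all $\eps$. This suffices, since $\beta$ does not depend on $\alpha$, and $\alpha_0$ is arbitrarily small.

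Define $\mathcal E_\rho$ using $\alpha'$. Let $N$ and $\nu'\le\nu_n$ be given by the hypothesis, with $\beta d$ in place of $\eps$. Then $\mathcal E_\rho(\nu')\le q^{2\tau\beta dN}$ for $\rho\le N$. Put
\[
N'=\lfloor N/2\rfloor,\qquad T=\lfloor N/(2D)\rfloor,\qquad\rho_*=\lfloor\eps N'/(2d)\rfloor.
\]
Let $Y_*$ be the union of the free $G_{\rho_*-D}$-orbits. Define
\[
\nu^{(0)}=\nu'|_{Y_*},\qquad\nu^{(i+1)}=(\mu^{*n_0}*\nu^{(i)})|_{Y_*}.
\]
Then $\nu^{(i)}\le\nu_{n+in_0}$. By~\eqref{eq:free} and~\eqref{eq:start}, each restriction removes mass $O(q^{-c\rho_*})$.

For $\rho\le\rho_*$, we trivially have $\mathcal E_\rho(\nu^{(i)})\le q^{\tau d\rho_*}$. For larger $\rho$, Lemma~\ref{lem:contract} applies. By induction on $i$,
\[
\mathcal E_\rho(\nu^{(i)})\le\max\bigl(q^{\tau d\rho_*},\,2^{-i}q^{2\tau\beta dN}\bigr)\qquad(\rho\le N-iD).
\]
By the choice of $\beta$, we get $\mathcal E_\rho(\nu^{(T)})\le q^{\tau\eps N'/2}$ for all $\rho\le N'$. Now remove from $\nu^{(T)}$, for each $\rho\le N'$, the $G_\rho$-orbits of mass greater than $q^{\eps N'-\alpha'd\rho}$. By Markov's inequality, this costs at most $N'q^{-\tau\eps N'/2}$. The remaining measure satisfies~\eqref{eq:frost} with $\alpha'$ and $N'$. The additional time $Tn_0$ is $O(r)$.
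\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N_0$ be the largest integer with
\[
c_r(\nu)+\nu\{\hgt>q^r\}+q^{-r}\le q^{-N_0}.
\]
Then $N_0\le r$, and we may assume that $N_0$ is large. Conditioning $\nu$ on $\{\hgt\le q^r\}$ introduces an error $O(q^{-N_0}\|f\|_\infty)$, so we may assume~\eqref{eq:hyp}. We may also assume that $\int f\,dm_X=0$. Let $G_l\times U$ realize the minimum in the definition of $\Sob(f)$.

Let $\theta>0$ be a small constant. Apply Proposition~\ref{prop:boot} with $\alpha=1-\theta$ and $\eps=\theta$, and let $N\gg N_0$ be the resulting scale. If $l>N/2$, then $\|f\|_\infty\le q^{-N/2}\Sob(f)$ and we are done. So assume $l\le N/2$. Fix $D_1$ such that $\|s\|\|s^{-1}\|\le q^{D_1}$ for all $s\in S$, and put $k=\lfloor N/(2D_1)\rfloor$. Then $P^kf$ is invariant under $G_N\times U$.

Let $n\ge Ar$ with $A$ large, and let $\nu'\le\nu_{n-k}$ be given by the proposition. By~\eqref{eq:free} and~\eqref{eq:start}, we may assume that $\nu'$ is supported on free $G_N$-orbits. Lift it to a measure $\tilde\nu\le\mu^{*(n-k)}*\nu$ on $X$. Each $(G_N\times U)$-orbit charged by $\tilde\nu$ has $\tilde\nu$-measure at most $q^{(d+1)\theta N-dN}$, and has $m_X$-measure $\gg q^{-dN}[U_0:U]^{-1}$. By the Cauchy--Schwarz inequality and~\eqref{eq:gap},
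\[
\Bigl|\int P^kf\,d\tilde\nu\Bigr|\ll q^{(d+1)\theta N/2}[U_0:U]^{1/2}\|P^kf\|_2\ll q^{(d+1)\theta N/2}e^{-ck}\Sob(f).
\]
The constants $c$ and $D_1$ do not depend on $\theta$. For small $\theta$, the right side is therefore $O(q^{-\kappa N}\Sob(f))$. The remaining part of $\mu^{*(n-k)}*\nu$ contributes $O(q^{-\kappa N}\|f\|_\infty)$. Since $N\gg N_0$, the theorem follows.
\end{proof}

\end{document}
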